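\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title[Julia sets of zero area]{Julia sets of zero area: hyperbolicity and maximal bifurcations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pu}{\mathbb{P}^1}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\Omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\tbif}{T_{\rm bif}}
\newcommand{\mubif}{\mu_{\rm bif}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
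\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
We prove that every polynomial whose Julia set has zero area is a limit of hyperbolic polynomials of the same degree, and that the same holds for rational maps without Herman rings. When almost every orbit converges to an attracting cycle, we also show that the critical points in the Julia set bifurcate independently. In particular, a polynomial with connected filled Julia set of zero area lies in the support of the bifurcation measure. No assumption is made on nearby maps.
\end{abstract}

\maketitle

\section{Introduction}

A quadratic polynomial whose Julia set has zero area can be approximated by hyperbolic ones. Indeed, either the parameter lies on the boundary of the Mandelbrot set, and Montel's theorem applies, or it is stable, and then it is hyperbolic because the Julia set carries no invariant line field \cite{mss, ly}.

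This argument breaks down when there are several critical points. One can make an active critical point periodic, but the others may be passive along the resulting hypersurface, for instance because of a line field on the Julia set of the \emph{perturbed} map. Having zero area is not an open condition, so the hypothesis does not rule this out. The purpose of this paper is to overcome this difficulty in every degree.

\medskip

Fix $d\geq 2$, and let $\Lambda$ be either the space $\Poly_d$ of monic centered polynomials or the space $\Rat_d$ of rational maps of degree $d$. A map is \emph{hyperbolic} if all its critical orbits converge to attracting cycles. The hyperbolicity conjecture asserts that such maps are dense in $\Lambda$. It is classical that they are dense in an open set of parameters if no map in this set has an invariant line field on its Julia set \cite{mss, mcms}.

For an individual map, hyperbolic approximations have been derived from rigidity or from expansion. Kozlovski and van Strien \cite{kvs} obtained them for finitely renormalizable polynomials without indifferent cycles, using puzzles and complex bounds. Aspenberg \cite{as} treated Misiurewicz and Collet-Eckmann maps with nonempty Fatou set. Our first result uses neither kind of information.

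\begin{theo}\label{theo:hyp}
Let $f$ be a polynomial, or a rational map without Herman rings, of degree $d\geq 2$. If the Julia set of $f$ has zero area, then $f$ is a limit of hyperbolic polynomials (resp. rational maps) of degree $d$.
\end{theo}

The map may be infinitely renormalizable, and may have Cremer points, Siegel disks or parabolic points. For instance the theorem applies to every polynomial whose Julia set has Hausdorff dimension less than $2$. It does not contain the result of \cite{kvs}, where nothing is assumed about area.

\medskip

The same difficulty lies behind a basic question on bifurcation currents. Let $\tbif$ be the bifurcation current on $\Lambda$ \cite{dem}. Its powers $\tbif^p$ detect simultaneous bifurcations of $p$ critical points \cite{bb, du3}. On $\Poly_d$ the top power is the \emph{bifurcation measure} $\mubif=\tbif^{d-1}$. By \cite{df}, its support is the Shilov boundary of the connectedness locus $\C$, and also the closure of the set of Misiurewicz polynomials.

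It is not easy to decide whether a given map belongs to these supports. Activity of the critical points is not enough, as shown by parabolic examples of Douady \cite[Example 6.13]{df} and of Inou and Mukherjee \cite{im}. On the other hand, Astorg, Cheraghi and Ch\'eritat \cite{acc} found holomorphic disks in $\supp(\mubif)$.

Call a map \emph{rigid} if it lies in no nontrivial $J$-stable family. Dujardin asked whether $\supp(\mubif)$ is the closure of the set of rigid parameters, first for cubic polynomials \cite[\S 5.1]{du1} and then in every degree \cite[Question 3.23]{du2}. The issue is to show that rigid maps belong to the support. We prove the following.

\begin{theo}\label{theo:supp}
Let $f\in\Lambda$, and assume that the orbit of Lebesgue almost every point converges to an attracting cycle. Let $p$ be the number of critical points in the Julia set, counted with multiplicity. Then
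$$f\in \supp(\tbif^p)\setminus\supp(\tbif^{p+1}).$$
\end{theo}

Thus for these maps all active critical points bifurcate independently. For polynomials the fixed point at infinity counts as an attracting cycle, and we get a new description of the support of the bifurcation measure. We write $\abs{E}$ for the area of $E$, and $J(f)$, $K(f)$ for the Julia and filled Julia sets.

\begin{coro}\label{coro:rigid}
In $\Poly_d$,
$$\supp(\mubif)=\overline{\set{f\in\C,\ \abs{K(f)}=0}}.$$
In particular, a polynomial with connected filled Julia set of zero area is a limit of Misiurewicz polynomials. A rigid cubic polynomial belongs to $\supp(\mubif)$, except possibly when all its cycles in $\cc$ are repelling and its Julia set has positive area.
\end{coro}

For polynomials these statements have a quantitative form, which holds with no hypothesis on the map. Distances are measured on the coefficients, and $\Hyp$ denotes the set of hyperbolic maps.

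\begin{theo}\label{theo:dist}
For every bounded set $\mathcal N\subset\Poly_d$ there is a constant $C$ such that
$$\dist(f,\Hyp)\leq C\abs{J(f)}^{1/2}\quad\text{for all } f\in \mathcal N,$$
and
$$\dist(f,\supp(\mubif))\leq C\abs{K(f)}^{1/2}\quad\text{for all } f\in \C.$$
\end{theo}

\medskip

The proofs rest on an extremal problem. Consider the maps which are conformally conjugate to a given one on a large part of its attracting basins. By Gronwall's area formula, the area omitted by the conjugacy is a plurisuperharmonic function of the map, with a definite amount of concavity. After adding a penalty term we minimize it. If the omitted area was small to begin with, the minimizer is close to the original map. The maximum principle then forces all the remaining critical points to bifurcate independently at the minimizer. This last step is where passive subvarieties are excluded, whatever the cause of their passivity.

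Several ingredients are borrowed. Gronwall's formula is a familiar tool for filled Julia sets \cite[Appendix A]{mi}, \cite{bu}. Binder, Makarov and Smirnov \cite{bms} applied the maximum principle to subharmonic functions on deformation spaces of polynomials, and the Shilov boundary point of view comes from \cite{df}. Indifferent cycles are removed by a variant of Shishikura's surgery \cite{sh}. Corollary \ref{coro:rigid} may be compared with the density of maximal cusps for Kleinian groups \cite{mc, cchs}, whose proof is quite different.

We do not answer Dujardin's question in full. Julia sets of positive area exist \cite{bc, al}, and for them we only obtain Theorem \ref{theo:dist}. In $\Rat_d$, and in $\Poly_d$ for $d\geq4$, we also leave open the case of rigid maps with Siegel disks or parabolic points.

\medskip

Section \ref{sec:prel} collects background material and introduces the area functional. In Section \ref{sec:frozen} we construct local families along which a basin is frozen. The extremal argument is carried out in Section \ref{sec:extremal}. Theorem \ref{theo:hyp} is proved in Section \ref{sec:hyp}, and the other results in Section \ref{sec:rigid}.


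\section{Preliminaries}\label{sec:prel}

\subsection{Bifurcation currents}\label{subs:currents}

We regard $\Poly_d$ as a submanifold of $\Rat_d$, so that every map has $2d-2$ critical points in $\pu$, counted with multiplicity. The Lyapunov exponent $L$ of the measure of maximal entropy is a continuous plurisubharmonic (psh) function on $\Lambda$, and $\tbif=dd^cL$. By convention $\supp(\tbif^0)=\Lambda$.

Some of our families are parameterized by reduced analytic sets. A function on such a set is called psh if it is upper semicontinuous and subharmonic along holomorphic disks.

Let $(h_w)_{w\in W}$ be a holomorphic family. Locally, choose a holomorphic family of homogeneous lifts $H_w:\cc^2\to\cc^2$, and let $G_w=\lim d^{-n}\log\norm{H_w^n}$. The function $G_w(X)$ is continuous and psh on $W\times(\cc^2\setminus\set0)$. It satisfies $G_w\circ H_w=d\,G_w$, and $G_w(X)-\log\norm X$ is bounded, locally uniformly in $w$.

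A marked critical point $c(w)$ is \emph{passive} if the maps $w\mapsto h_w^n(c(w))$ form a normal family, and \emph{active} otherwise. Given a holomorphic lift $\tilde c(w)\in\cc^2\setminus\set0$, put $u_c(w)=G_w(\tilde c(w))$. We use the following known facts; see \cite{du2} for an exposition.

\begin{enumerate}[(F1)]
\item Over a manifold, $c$ is passive if and only if $u_c$ is pluriharmonic. If all critical points are marked, $L(h_w)-\sum_c u_c(w)$ is pluriharmonic \cite{dem}. Moreover $(dd^cu_c)^2=0$ \cite{du3}.
\item If $c$ is active on a disk, then it is periodic for some parameter in this disk. There are also infinitely many parameters where it falls, non persistently, on a repelling cycle. Both assertions follow from Montel's theorem, applied respectively to three iterated preimages of $c$ and to three repelling points.
\item In $\Poly_d$, $\supp(\mubif)$ is the closure of the set of \emph{Misiurewicz} polynomials, those for which all critical points in $\cc$ fall on repelling cycles \cite{df}.
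\end{enumerate}

\subsection{Two facts from pluripotential theory}

The first one is the comparison principle \cite{bt}, in the following form.

\begin{lem}\label{lem:comparison}
Let $X$ be a locally closed complex submanifold of $\cc^N$ of dimension $n$, and $O\Subset X$ an open set. Let $u$ and $\Psi$ be continuous psh functions near $\overline O$, with $(dd^cu)^n=0$. If $\Psi\leq u$ on $\partial O$, then $\Psi\leq u$ on $O$.
\end{lem}

The second one allows us to pass from a subfamily to the full parameter space.

\begin{lem}\label{lem:restriction}
Assume that $\tbif^p=0$ on an open set $U\subset\Lambda$. If $X$ is a manifold and $\iota:X\to U$ is holomorphic, then $(dd^c(L\circ\iota))^p=0$.
\end{lem}

\begin{proof}
Work in a chart of $\Lambda$, and let $\varrho$ be a smoothing kernel with small support. Then
$$\int \big(dd^cL(\iota+a)\big)^p\varrho(a)\,da=\iota^*\big(\tbif^p*\varrho\big)=0.$$
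Indeed, the first equality is clear for a smooth potential, and both sides are continuous under uniform convergence of psh potentials. The integrand is a positive current, so it vanishes for almost every small $a$. Now let $a\to0$ and use the uniform continuity of $L$.
\end{proof}

\subsection{The area functional}\label{subs:area}

Fix $R>0$ and put $\Delta=\set{\abs z>R}\cup\set\infty$. If $\om\subset\pu$ is an open set containing $\infty$, not necessarily connected, let $\Sigma(\om)$ be the set of injective holomorphic maps $\phi:\om\to\pu$ such that $\phi(z)=z+O(1/z)$ at infinity.

Assume that $\overline\Delta\subset\om$. Koebe's theorem gives $\abs{\phi(z)}\leq 2\max(\abs z,R)$ for $\phi\in\Sigma(\om)$, and $\Sigma(\om)$ is a normal family. Write $\norm{\cdot}_2$ for the norm of $L^2(\set{\abs z>R})$. If $\phi(z)=z+\sum_{n\geq1} b_nz^{-n}$ on $\Delta$, we set
\begin{equation}\label{eq:energy}
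e(\phi)=\norm{\phi'-1}_2^2=\pi\sum_{n\geq1}n\abs{b_n}^2R^{-2n}.
\end{equation}
Given an open set $\om'$ with $\overline\Delta\subset\om'\Subset\om$, define
\begin{equation}\label{eq:theta}
\Theta(\phi)=-\abs{\cc\setminus\phi(\om')}-\tfrac12\, e(\phi).
\end{equation}

\begin{lem}\label{lem:area}
The function $\Theta$ is continuous on $\Sigma(\om)$. If $(\phi_w)$ is a holomorphic family in $\Sigma(\om)$ and $\phi\in\Sigma(\om)$ is fixed, then
$$w\mapsto \Theta(\phi_w)-\tfrac14\norm{\phi_w'-\phi'}_2^2$$
is psh.
\end{lem}

\begin{proof}
Gronwall's formula reads $\abs{\cc\setminus\phi(\Delta)}=\pi R^2-e(\phi)$. Since $\phi$ is injective, it follows that
$$\Theta(\phi)=\tfrac12\norm{\phi'-1}_2^2+\int_{\om'\cap\set{\abs z<R}}\abs{\phi'}^2-\pi R^2 .$$
This proves continuity. The quantities $\norm{\phi_w'-1}_2^2$ and $\int\abs{\phi_w'}^2$ are psh in $w$, and the difference $\norm{\phi_w'-1}_2^2-\norm{\phi_w'-\phi'}_2^2$ is pluriharmonic. The second assertion follows.
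\end{proof}

\subsection{Roots of iterates}

The next observation will let us recover a map from one of its iterates.

\begin{lem}\label{lem:roots}
For every $k\geq1$, a map $f\in\Rat_d$ is isolated in $\set{h\in \Rat_d,\ h^k=f^k}$.
\end{lem}

\begin{proof}
Choose $n$ so that the set $P$ of fixed points of $f^{kn}$ has more than $2d$ elements. If $h^k=f^k$, then $h$ commutes with $f^{kn}$, so it maps $P$ into $P$, as does $f$. Since $P$ is finite, $h=f$ on $P$ when $h$ is close to $f$. Two maps of degree $d$ which agree at $2d+1$ points are equal.
\end{proof}


\section{Freezing a basin}\label{sec:frozen}

\begin{defi}
A \emph{basin} of a rational map is a nonempty union $\A$ of full basins of attraction of attracting cycles. The critical points outside $\A$ are called \emph{free}. Their number, counted with multiplicity, is denoted by $p(\A)$.
\end{defi}

We show in this section that one can keep the dynamics on a compact part of $\A$ conformally fixed, and still have one degree of freedom for each free critical point. The proof is a count of equations, and no transversality is needed.

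\begin{prop}\label{prop:frozen}
Let $h\in\Lambda$, let $\A$ be a basin of $h$, and put $p=p(\A)$. Let $V\Subset\A$ be an open set with $h(V)\subset V$. Assume that $V$ contains $\infty$, as well as all the attracting cycles and critical points lying in $\A$.

Then there exist an analytic set $W$ of pure dimension at least $p$, a point $w_0\in W$, and holomorphic families $h_w\in\Lambda$, $\chi_w\in\Sigma(V)$ and $c_1(w),\ldots,c_{2d-2}(w)\in\pu$ parameterized by $W$, such that:
\begin{enumerate}[i.]
\item $h_{w_0}=h$, $\chi_{w_0}=\mathrm{id}$, and $h_w\neq h$ for $w\neq w_0$;
\item $h_w\circ\chi_w=\chi_w\circ h$ on $V$;
\item the $c_i(w)$ are the critical points of $h_w$, and $c_i(w)\in\chi_w(V)$ if and only if $i>p$.
\end{enumerate}
\end{prop}

\begin{proof}
List the critical points $c_1,\ldots,c_{2d-2}$ of $h$, starting with the free ones. Let $\ell$ be the number of cycles in $\A$ which are attracting but not superattracting. We start from the set of triples
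$$w=\big(h_w,(c_i(w)),(\kappa_j)\big)\in\Rat_d\times(\pu)^{2d-2}\times\cc^\ell$$
such that $(c_i(w))$ is a list of the critical points of $h_w$, near the point $w_0=(h,(c_i),(1,\ldots,1))$. This set is locally defined by $2d-2$ equations, so its components have dimension at least $2d+1+\ell$. We will cut it by further equations, shrinking it around $w_0$ when needed. Each attracting periodic point $\alpha\in\A$ has a holomorphic continuation $\alpha(w)$.

\medskip

We first construct $\chi_w$ near the cycles. For the $j$-th cycle with nonzero multiplier, we require that the multiplier of its continuation be constant. Let $\psi_w$ be the Koenigs coordinate at one point of the cycle, normalized to have derivative $1$ in a fixed chart. Put $\chi_w=\psi_w^{-1}\circ(\kappa_j\psi_{w_0})$ near this point, and transport this map along the cycle by the dynamics.

For a superattracting cycle, we require that $c_i(w)=\alpha(w)$ whenever $c_i$ is a point $\alpha$ of the cycle. The local degrees along the cycle are then constant. So B\"ottcher's theorem provides a conjugacy $\chi_w$ near the cycle, which is holomorphic in $w$ and equal to the identity at $w_0$.

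Choose a neighborhood $V_0$ of the cycles with $h(\overline V_0)\subset V_0$. We take it so small that $\chi_w$ is defined near $\overline V_0$, and that the only critical points in $V_0$ are those on the cycles. For each $c_i\in\A$ let $n_i\geq0$ be the first time at which its orbit enters $V_0$. When $n_i\geq 1$ we impose the equation
\begin{equation}\label{eq:entry}
h_w^{n_i}(c_i(w))=\chi_w\big(h^{n_i}(c_i)\big).
\end{equation}
When $n_i=0$ it already holds. So far we have used $\ell+(2d-2-p)$ equations.

\medskip

We now extend $\chi_w$. Choose $N$ such that $\overline V\subset h^{-N}(V_0)$. We look for a solution, close to the identity, of
\begin{equation}\label{eq:lift}
h_w^N\circ\chi_w=\chi_w\circ h^N
\end{equation}
near $\overline V$. The right hand side is already defined. Fix $z_0\in \overline V$, let $\delta$ be the local degree of $h^N$ at $z_0$, and put $y(w)=\chi_w(h^N(z_0))$.

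A critical point of $h_w^N$ near $z_0$ is mapped by some $h_w^j$, $j<N$, to a point $c_i(w)$ with $h^j(z_0)=c_i$. Since $h^{N-j}(c_i)=h^N(z_0)\in V_0$, we have $N-j\geq n_i$. By \eqref{eq:entry} and the conjugacy on $V_0$, the corresponding critical value is $y(w)$.

Hence, near $z_0$, the map $h_w^N$ is a connected covering of degree $\delta$ of a disk, branched only over $y(w)$. In a chart at the target we can therefore write $h_w^N=y(w)+\xi_w^\delta$, where $\xi_w$ is a local coordinate depending holomorphically on $w$. Likewise $\chi_w\circ h^N=y(w)+\tilde\xi_w^{\,\delta}$, with $\tilde\xi_{w_0}=\xi_{w_0}$. Then $\xi_w^{-1}\circ\tilde\xi_w$ solves \eqref{eq:lift} near $z_0$.

A solution close to the identity is unique near the regular points of $h^N$. So finitely many local solutions patch together to a solution near $\overline V$, which extends the previous $\chi_w$. It is injective on $\overline V$ because it is $C^1$ close to the identity. The maps $h_w\circ\chi_w$ and $\chi_w\circ h$ are both close to $h$, and they become equal after composition with $h_w^N$. So they coincide, which gives \emph{ii}.

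Finally we impose the three equations expressing that $\chi_w(z)=z+O(1/z)$ at infinity, and let $W$ be an irreducible component through $w_0$ of the resulting set. Its dimension is at least
$$(2d+1+\ell)-\ell-(2d-2-p)-3=p.$$

\medskip

It remains to check the other assertions. If $h\in\Poly_d$, then \emph{ii} and the normalization give $h_w(z)=z^d+O(z^{d-2})$ at infinity, so $h_w\in\Poly_d$.

For $i\leq p$ the point $c_i(w)$ is close to the complement of $\A$, so it is not in $\chi_w(V)$. By \emph{ii}, this set contains $2d-2-p$ critical points of $h_w$. This proves \emph{iii}.

If $h_w=h$, then $c_i(w)=c_i$ for all $i$. Moreover, each cycle with nonzero multiplier attracts a critical point with infinite orbit, and for this point \eqref{eq:entry} forces $\kappa_j=1$. Thus $w=w_0$.
\end{proof}


\section{The extremal argument}\label{sec:extremal}

All our results are derived from the following statement. The notation $\Delta$, $\Sigma$ and $e$ is that of \S\ref{subs:area}.

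\begin{thm}\label{thm:key}
Let $g\in\Lambda$ and let $\A$ be a basin of $g$ containing $\overline\Delta$. Assume that $g^k(\Delta)\cap\Delta\neq\emptyset$ for some $k\geq1$. Fix $\eta>\abs{\cc\setminus\A}$ and a compact set $\B\subset\Lambda$ containing $g$.

Then there exist $h\in\B$, an open set $\om\supset\overline\Delta$ with $g(\om)\subset\om$, and $\phi\in\Sigma(\om)$ such that
$$h\circ\phi=\phi\circ g\quad\text{and}\quad e(\phi)\leq2\eta,$$
with the following property: if $h$ is an interior point of $\B$, then
$$h\in\overline{\Hyp}\cap\supp\big(\tbif^{p(\A)}\big).$$
\end{thm}

The pair $(h,\phi)$ will maximize $\Theta$ among conformal models of $g$ in which the free critical points stay out of the basin. In \S\ref{subs:barrier} we remove this constraint, at the cost of subtracting a multiple of a potential of $\tbif$. The two conclusions then follow from two versions of the maximum principle.

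Put $p=p(\A)$. If $p=0$ then $g$ is hyperbolic and we take $h=g$, so we assume that $p\geq1$.

\subsection{A compact family of conjugacies}

Let $\om_0$ be a union of small disks around the attracting periodic points in $\A$, with $g(\overline\om_0)\subset\om_0$. The sets $\om_n=g^{-n}(\om_0)$ exhaust $\A$, and $\overline\om_n\subset\om_{n+1}$. Choose $N$ so large that:
\begin{itemize}
\item[-] $\om_N$ contains $\overline\Delta$ and all critical points in $\A$, and $\abs{\cc\setminus\om_N}<\eta$;
\item[-] each attracting cycle in $\A$ has a point lying in the same component of $\om_N$ as a critical point.
\end{itemize}
The second condition can be met because the immediate basin of the cycle contains a critical point. Put $\om'=\om_N$ and $\om=\om_{N+1}$, and define $\Theta$ by \eqref{eq:theta}.

Let $\K$ be the set of pairs $(h,\phi)\in\B\times\Sigma(\om)$ such that $h\circ\phi=\phi\circ g$ on $\om$, and such that the orbits of the critical points of $h$ lying outside $\phi(\om)$ never enter $\phi(\om)$. There are exactly $p$ such critical points. Notice that $(g,\mathrm{id})\in\K$.

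\begin{lem}\label{lem:compact}
The set $\K$ is compact.
\end{lem}

\begin{proof}
Let $(h_n,\phi_n)$ be a sequence in $\K$. After extraction it converges to a pair $(h,\phi)$, with $h\in\B$ and $h\circ\phi=\phi\circ g$.

Suppose that $\phi$ is constant on some component of $\om$. By the functional equation, it is then constant on all the components which meet a certain attracting cycle. Let $\alpha$ be a point of this cycle, $m$ its period and $\rho$ its multiplier. There are two cases.
\begin{itemize}
\item[-] If $\rho\neq0$, use the fact that one of these components contains a critical point of $g$. It follows that the orbit of $\phi(\alpha)$ contains a critical point of $h$. But $(h^m)'(\phi(\alpha))=\lim (h_n^m)'(\phi_n(\alpha))=\rho$, a contradiction.
\item[-] If $\rho=0$, write $g^m(z)=\alpha+a(z-\alpha)^\delta+\cdots$ in a chart, with $a\neq0$ and $\delta\geq2$. The coefficient of order $\delta$ of $h_n^m$ at $\phi_n(\alpha)$ is $a\,\phi_n'(\alpha)^{1-\delta}$. It tends to infinity, which contradicts the convergence of $h_n$.
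\end{itemize}
Thus $\phi$ is nowhere locally constant, and $\phi\in\Sigma(\om)$ by Hurwitz's theorem.

Let $c\notin\phi(\om)$ be a critical point of $h$. It is the limit of critical points $c_n$ of $h_n$. For large $n$ we have $c_n\notin\phi_n(\om)$, since the critical points in $\phi_n(\om)$ converge to points of $\phi(\om)$. If $h^j(c)\in\phi(\om)$ for some $j$, then $h_n^j(c_n)\in\phi_n(\om)$ for large $n$, which is excluded. So $(h,\phi)\in\K$.
\end{proof}

From now on $(h,\phi)$ denotes a point of $\K$ where $\Theta$ is maximal. We have
$$-\tfrac12\, e(\phi)\geq\Theta(\phi)\geq\Theta(\mathrm{id})>-\eta,$$
so $e(\phi)\leq2\eta$. We assume in the rest of the proof that $h$ is an interior point of $\B$.

\subsection{A barrier}\label{subs:barrier}

Let $V=\phi(\om)$. Since $g(\om)\Subset\om$, we have $h(\overline V)\subset V$. Thus $V$ is relatively compact in the basin $\bigcup_n h^{-n}(V)$ of $h$. By the definition of $\K$, all critical points in this basin lie in $V$, and there are $p$ free ones.

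Apply Proposition \ref{prop:frozen}, and view $W$ as an analytic subset of an open set in some $\cc^{N'}$. Let $B$ be a small ball centered at $w_0$. We choose it so that, for $w\in W\cap \overline B$, we have $h_w\in\B$, and $h_w^k\neq h^k$ unless $w=w_0$. This is possible by Lemma \ref{lem:roots}. Let $u_i$ be the potential associated with $c_i$ in \S\ref{subs:currents}, and put $u=u_1+\cdots+u_p$.

\begin{lem}\label{lem:barrier}
There exist constants $A>0$ and $m\in\mathbb R$, and a psh function $\Psi$ with continuous exponential near $W\cap\overline B$, such that $F=\Psi-Au$ satisfies
$$F(w_0)>m\quad\text{and}\quad F<m\ \text{ on } W\cap\partial B.$$
\end{lem}

\begin{proof}
Put $\phi_w=\chi_w\circ\phi\in\Sigma(\om)$ and
$$\theta(w)=\Theta(\phi_w)-\tfrac14\norm{\phi_w'-\phi'}_2^2.$$
By Lemma \ref{lem:area}, $\theta$ is continuous and psh.

Let $Y$ be the set of $w\in W\cap\overline B$ for which the orbits of $c_1(w),\ldots,c_p(w)$ avoid $\chi_w(V)$. It is compact and contains $w_0$. If $w\in Y$, then $(h_w,\phi_w)\in\K$, so $\theta(w)\leq\theta(w_0)$. Equality forces $\phi_w=\phi$ on $\Delta$. In that case $h_w^k=h^k$ on the nonempty open set $\phi(\Delta\cap g^{-k}(\Delta))$, and so $w=w_0$.

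It follows that there is $\delta>0$ such that $\theta<\theta(w_0)-\delta$ on $Y\cap\partial B$. In other words, the compact set
$$E=\set{w\in W\cap\partial B,\ \theta(w)\geq\theta(w_0)-\delta}$$
is disjoint from $Y$.

We now penalize the parameters in $E$. Let $\alpha$ range over the attracting periodic points of $h$ in $V$, and let $\tilde\alpha(w)$ be a holomorphic lift of $\chi_w(\alpha)$. For $M\geq1$, define
$$\beta_M(w)=\sum_{i=1}^p\sum_\alpha\Big(\log\abs{H_w^M(\tilde c_i(w))\wedge\tilde\alpha(w)}-d^Mu_i(w)\Big).$$
We have $d^Mu_i(w)=G_w(H_w^M(\tilde c_i(w)))=\log\norm{H_w^M(\tilde c_i(w))}+O(1)$. If $\sigma\leq1$ denotes the chordal distance, we get
$$\beta_M(w)=\sum_{i=1}^p\sum_\alpha\log\sigma\big(h_w^M(c_i(w)),\chi_w(\alpha)\big)+O(1),$$
where the error is uniform in $M$ and in $w\in W\cap \overline B$. This has three consequences, with a constant $C>0$ independent of $M$:
\begin{itemize}
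\item[-] $\beta_M\leq C$ on $W\cap\overline B$;
\item[-] $\beta_M(w_0)\geq-C$, because the free critical orbits of $h$ avoid $V$;
\item[-] $\beta_M\to-\infty$ uniformly on $E$.
\end{itemize}
For the last one, observe that near each point of $E$ some fixed iterate of a free critical point lies in $\chi_w(V)$. By the conjugacy, its orbit then converges to an attracting cycle, locally uniformly in $w$.

Put $\e=\delta/(3C)$, $F=\theta+\e\beta_M$ and $m=\theta(w_0)-\delta/2$. Then $F(w_0)\geq\theta(w_0)-\delta/3>m$. On $(W\cap\partial B)\setminus E$ we have $F\leq\theta(w_0)-2\delta/3<m$. If $M$ is large, we also have $F<m$ on $E$. By construction $F$ has the required form.
\end{proof}

In the next two paragraphs we work in the set
$$O=\set{w\in W\cap B,\ F(w)>m}.$$
It is a neighborhood of $w_0$, relatively compact in $W\cap B$. The function $F$ is continuous on $\overline O$ and equal to $m$ on $\partial O$.

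\subsection{Hyperbolic parameters}

The barrier prevents the free critical points from being all passive along a subvariety.

\begin{lem}\label{lem:active}
Let $Z\subset W$ be a closed analytic subset without isolated points, which meets $O$. Then one of $c_1,\ldots,c_p$ is active along some holomorphic disk contained in $Z\cap O$.
\end{lem}

\begin{proof}
Otherwise, by (F1), $u$ is harmonic along every disk in $Z\cap O$, so $F$ is subharmonic along such disks. The set of points where $F|_{Z\cap\overline O}$ is maximal is a compact subset of $O$. Choose a point in this set where $\norm w^2$ is maximal. Through it passes a nonconstant holomorphic disk contained in $Z\cap O$. By the maximum principle $F$ is constant on this disk. Therefore $\norm w^2$ has an interior maximum on the disk, which is impossible.
\end{proof}

We construct inductively analytic sets $W=Z_0\supset Z_1\supset\cdots\supset Z_p$, all meeting $O$. The set $Z_j$ will be defined in $W$ by $j$ equations of the form $h_w^{n}(c_i(w))=c_i(w)$, involving distinct indices $i\leq p$.

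Assume that $Z_j$ has been constructed, with $j<p$. Its components have dimension at least $p-j\geq1$. By Lemma \ref{lem:active}, some $c_i$ with $i\leq p$ is active along a disk in $Z_j\cap O$. This index has not been used before, since a persistently periodic point is passive. By (F2), $c_i$ is periodic at some point of the disk. We add the corresponding equation to get $Z_{j+1}$.

At a point $w\in Z_p\cap O$ the free critical points are periodic, and the others lie in $\chi_w(V)$. So $h_w$ is hyperbolic. Since $B$ can be taken arbitrarily small, we conclude that $h\in\overline{\Hyp}$.

\subsection{The support of $\tbif^p$}

Suppose that $\tbif^p=0$ near $h$. Taking $B$ small enough, we infer from Lemma \ref{lem:restriction} that $(dd^cL(h_w))^p=0$ on the regular part $X$ of $W\cap B$. The critical points $c_i$ with $i>p$ are passive, so $dd^cL(h_w)=dd^cu$ by (F1). Since $n=\dim W\geq p$, we get $(dd^cu)^n=0$ on $X$.

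Let $\zeta$ be a holomorphic function near $\overline B$, with $\abs\zeta\leq1$, which vanishes on the singular set of $W$ but not identically near $w_0$ in $W$. For small $t>0$ the set
$$O'=\set{w\in W\cap B,\ F(w)+t\log\abs{\zeta(w)}>m}$$
is nonempty and relatively compact in $X$. The function $\Psi+t\log\abs\zeta-m$ is continuous and psh near $\overline{O'}$. It equals $Au$ on $\partial O'$ and exceeds $Au$ in $O'$. This contradicts Lemma \ref{lem:comparison}. Hence $h\in\supp(\tbif^p)$, and Theorem \ref{thm:key} is proved.\qed

\subsection{Passing to the limit}

We will mostly use Theorem \ref{thm:key} in the following form.

\begin{cor}\label{cor:limit}
Let $f\in\Lambda$ be such that $f^k(\Delta)\cap\Delta\neq\emptyset$ for some $k\geq1$. Let $g_n\to f$ in $\Lambda$, and let $\A_n$ be a basin of $g_n$ containing $\overline\Delta$. If $\abs{\cc\setminus\A_n}\to0$, then $f\in\overline\Hyp$. If moreover $p(\A_n)=p$ for all $n$, then $f\in\supp(\tbif^p)$.
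\end{cor}

\begin{proof}
By Lemma \ref{lem:roots}, there is a compact neighborhood $\B$ of $f$ which contains no other solution of $h^k=f^k$. For large $n$, Theorem \ref{thm:key} applies to $g_n$. It gives $h_n\in\B$ and conjugacies $\phi_n$ with $e(\phi_n)\to0$. By \eqref{eq:energy}, $\phi_n\to\mathrm{id}$ locally uniformly in $\Delta$.

Let $h$ be a cluster value of $(h_n)$. Passing to the limit in $h_n^k\circ\phi_n=\phi_n\circ g_n^k$, we obtain $h^k=f^k$ on $\Delta\cap f^{-k}(\Delta)$, hence $h=f$. So $h_n\to f$, and $h_n$ is eventually an interior point of $\B$. The result follows because $\overline\Hyp$ and $\supp(\tbif^p)$ are closed.
\end{proof}

\begin{rmk}\label{rmk:chart}
The condition on $\Delta$ is only a choice of coordinates. For a polynomial we take $R$ large and $k=1$. If a rational map has an attracting, Siegel or parabolic cycle, there is a round disk whose closure lies in the Fatou set and which meets one of its iterates. In the first two cases take a small disk around the periodic point. In the parabolic case take a disk centered on an attracting axis, at a small distance $r$ from the periodic point, with radius a small multiple of $r$. A M\"obius conjugacy turns this disk into $\Delta$.
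\end{rmk}


\section{Approximation by hyperbolic maps}\label{sec:hyp}

To apply Corollary \ref{cor:limit} we need to turn Siegel and parabolic cycles into attracting ones. Shishikura's surgery \cite{sh} does this. We give the details of a variant, because we must make sure that the new basins capture most of the old Fatou set.

\begin{prop}\label{prop:surgery}
Let $f\in\Lambda$ have no Herman rings, and let $Q$ be a nonempty compact subset of its Fatou set. Then there are maps $g\in\Lambda$, arbitrarily close to $f$, having a basin which contains $Q$.
\end{prop}

\begin{proof}
By Sullivan's theorem and the classification of periodic components \cite{mi}, every Fatou orbit is attracted by an attracting or parabolic cycle, or falls into a cycle of Siegel disks. There are finitely many such cycles. Let $Q'$ be a compact neighborhood of $Q$ in the Fatou set.

Choose a point $a$ in the Fatou set which is not periodic and does not belong to a periodic Siegel disk. Let $D$ be a small closed disk around $a$, contained in the Fatou set and free of periodic points, such that $f^n(D)\cap D=\emptyset$ for all $n\geq1$.

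In each cycle of Siegel disks, choose an invariant cycle of closed subdisks, which are round in the linearizing coordinates. We take them so large that their interiors contain all forward images of $Q'\cup D$ lying in these Siegel disks.

Along each parabolic cycle, choose local coordinates $\zeta$ in which $f$ is the identity from each point to the next, except for one step where it reads
$$\zeta\mapsto\omega\zeta\big(1-\zeta^\nu+O(\zeta^{\nu+1})\big),\qquad\omega^\nu=1.$$
In terms of $Z=\zeta^{-\nu}$, this step is $Z\mapsto Z+\nu+o(1)$.

By Runge's theorem with interpolation, there is a vector field $v$, holomorphic on $\pu\setminus\set a$, such that:
\begin{itemize}
\item[-] $v$ points strictly inward along the boundaries of the Siegel subdisks;
\item[-] $v=(-\zeta+O(\zeta^{\nu+1}))\,\partial/\partial\zeta$ at each parabolic periodic point;
\item[-] $v(\infty)=0$ if $\Lambda=\Poly_d$.
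\end{itemize}
Near a parabolic point the flow of $v$ satisfies $\dot Z=\nu Z+O(1)$. So it increases $\re Z$ in the region $\set{\re Z>T}$ when $T$ is large.

Let $P$ be the union of the open Siegel subdisks, of the regions $\set{\re Z>T}$, and of small disks around the attracting cycles which are mapped compactly into each other. We may assume that $\overline P\cap D=\emptyset$. There is an integer $N$ such that $f^N(Q'\cup D)\subset P$.

\medskip

Multiply $v$ by a smooth cutoff function, equal to $0$ near $a$ and to $1$ outside a compact subset of the interior of $D$. Let $\Xi_t$ be the flow of the resulting field, and put $\tilde g_t=f\circ\Xi_t$. For small $t>0$ this is a quasiregular map of degree $d$. It is holomorphic outside $D$, and its dilatation tends to $1$ as $t\to0$.

For small $t>0$ we have $\tilde g_t(P)\subset P$, and every orbit in $P$ converges to an attracting cycle of $\tilde g_t$. Indeed, the Siegel subdisks and the disks around attracting cycles are mapped compactly into each other. The parabolic cycles are still periodic, and have become attracting. In the regions $\set{\re Z>T}$, the quantity $\re Z$ increases by at least $\nu/2$ per period, so orbits converge to the cycle.

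By continuity, $\tilde g_t^N(Q'\cup D)\subset P$, and $\tilde g_t^n(D)\cap D=\emptyset$ for $1\leq n\leq N$. Hence every orbit visits $D$ at most once. Pulling back the standard conformal structure, we obtain an invariant structure whose dilatation is at most that of $\Xi_t$.

Let $\Phi_t$ be the straightening map fixing $0$, $1$ and $\infty$. Then $\Phi_t\to\mathrm{id}$, and $g_t=\Phi_t\circ\tilde g_t\circ\Phi_t^{-1}$ is a rational map converging to $f$. The set $\Phi_t(Q')$ lies in a basin of $g_t$, and it contains a fixed neighborhood of $Q$ when $t$ is small.

If $\Lambda=\Poly_d$, then $\infty$ is totally invariant under $g_t$. An affine conjugacy close to the identity makes $g_t$ monic and centered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hyp}]
In the polynomial case we may assume that $f\in\Poly_d$. The Fatou set is nonempty and there are no Herman rings. By Remark \ref{rmk:chart}, we may thus assume that $\overline\Delta$ lies in the Fatou set and that $f^k(\Delta)\cap\Delta\neq\emptyset$ for some $k\geq 1$.

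Since $\abs{J(f)}=0$, there are compact subsets $Q_n\supset\overline\Delta$ of the Fatou set with $\abs{\cc\setminus Q_n}\to0$. Proposition \ref{prop:surgery} provides maps $g_n\to f$ with basins $\A_n\supset Q_n$. We conclude by Corollary \ref{cor:limit}.
\end{proof}


\section{Rigid parameters and the bifurcation measure}\label{sec:rigid}

\subsection{Independence of critical points}

\begin{proof}[Proof of Theorem \ref{theo:supp}]
Let $\A$ be the union of all attracting basins of $f$. It has full measure, so it is the whole Fatou set, and $p(\A)=p$. Choose coordinates as in Remark \ref{rmk:chart}, and apply Corollary \ref{cor:limit} to the constant sequence $g_n=f$. This gives $f\in\supp(\tbif^p)$.

The other assertion is standard. For maps close to $f$, at most $p$ critical points lie outside the attracting basins which continue those of $f$. Outside a hypersurface of $\Lambda$ the critical points can be marked locally. By (F1), $\tbif$ is there a sum of at most $p$ currents with vanishing square, so $\tbif^{p+1}=0$. Since $L$ is continuous, $\tbif^{p+1}$ gives no mass to the hypersurface. Hence it vanishes near $f$.
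\end{proof}

\subsection{Rigid polynomials}

\begin{proof}[Proof of Corollary \ref{coro:rigid}]
If $f\in\C$ and $\abs{K(f)}=0$, then almost every orbit tends to infinity, and the $d-1$ finite critical points lie in $K(f)=J(f)$. So $f\in\supp(\mubif)$ by Theorem \ref{theo:supp}. Conversely, a Misiurewicz polynomial has a connected filled Julia set of zero area. With (F3), this proves the first two assertions.

Now let $f$ be a rigid cubic polynomial. An escaping critical point, or an attracting cycle in $\cc$, gives rise to a nontrivial deformation \cite{mcms, du1}. So $f\in\C$, and $f$ has no attracting cycle in $\cc$. If all its cycles in $\cc$ are repelling, then $K(f)=J(f)$, and the first assertion applies when $\abs{J(f)}=0$.

It remains to treat the case where $f$ has an indifferent cycle, of period $n$ and multiplier $\rho$. This case is essentially known (compare \cite[\S 1]{acc}), and we recall the argument.

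Let $\Gamma\subset\Poly_3$ be the algebraic curve of maps whose $n$-th iterate has a fixed point of multiplier $\rho$. Since $f$ is rigid, some critical point $c$ is active along a branch of $\Gamma$, in every neighborhood of $f$. By (F2), there are smooth points $f'$ of $\Gamma$, arbitrarily close to $f$, where $c$ falls on a repelling cycle, non persistently along $\Gamma$.

This relation defines a curve through $f'$. Let $\Gamma'$ be one of its local branches. It is not contained in $\Gamma$, so the multiplier of the indifferent cycle is not constant along it. Therefore $\Gamma'$ is unstable near $f'$. As $c$ is passive on $\Gamma'$, the other critical point is active. By (F2) again, $f'$ is a limit of Misiurewicz polynomials. Hence so is $f$, and (F3) completes the proof.
\end{proof}

\subsection{Distance estimates}

\begin{proof}[Proof of Theorem \ref{theo:dist}]
Since $\C$ is compact, we may assume that $\C\subset\mathcal N$. Choose $R$ such that $\abs{g(z)}\geq2\abs z$ for all $\abs z\geq R$ and all $g$ within distance $1$ of $\mathcal N$.

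Let $g$ be such a polynomial, and let $\A$ be a basin of $g$ containing $\infty$. Then $\overline\Delta\subset\A$ and $\abs{\cc\setminus\A}<\pi R^2$. Apply Theorem \ref{thm:key} with $\abs{\cc\setminus\A}<\eta\leq\pi R^2$, taking for $\B$ a large closed ball.

By \eqref{eq:energy}, the Laurent coefficients of $\phi$ satisfy $\abs{b_n}\leq R^n(2\eta/\pi)^{1/2}$. The map $h=\phi\circ g\circ\phi^{-1}$ is the polynomial part of $g\circ\phi^{-1}$. So its coefficients are polynomials in $b_1,\ldots,b_{d-1}$ and in the coefficients of $g$, and $h=g$ when these $b_n$ vanish. Therefore $\dist(g,h)\leq C\eta^{1/2}$, where $C$ depends only on $\mathcal N$ and $d$. In particular $h$ is an interior point of $\B$ if this ball is large enough.

Letting $\eta$ decrease to $\abs{\cc\setminus\A}$, we obtain
\begin{equation}\label{eq:dist}
\dist\Big(g,\ \overline\Hyp\cap\supp\big(\tbif^{p(\A)}\big)\Big)\leq C\abs{\cc\setminus\A}^{1/2}.
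\end{equation}

If $f\in\C$, apply \eqref{eq:dist} to $g=f$ and to the basin of infinity, for which $p(\A)=d-1$. This is the second estimate.

For the first one, let $f\in\mathcal N$. Proposition \ref{prop:surgery} provides polynomials $g_n\to f$ with basins $\A_n\ni\infty$ such that $\limsup\abs{\cc\setminus\A_n}\leq\abs{J(f)}$. Apply \eqref{eq:dist} to $g_n$ and let $n\to\infty$.
\end{proof}

\end{document}
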